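\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}{Question}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def \mr {{\mathbb R}}
\def \ms {{\mathbb S}}
\def \mcn {{\mathcal N}}
\def \eps {\epsilon}
\def \la {\lambda}
\def \ga {\gamma}
\def \lan {\langle}
\def \ran {\rangle}
\def \p {\partial}
\def \ha {\tfrac12}
\def \im {\operatorname{Im}}
\def \dive {\operatorname{div}}
\numberwithin{equation}{section}
\title[Inverse Scattering For Long Range Metrics]{Inverse Scattering On Asymptotically Euclidean Manifolds With Long Range Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

We show that an asymptotically Euclidean manifold of dimension $n\geq 3$ is determined by its scattering matrix, once the radial coordinate is normalized. The metric is not assumed to be known near infinity. It may approach the flat one at an arbitrarily slow polynomial rate, and the topology and the trapped set are arbitrary. This inverse problem was the motivation for S\'a Barreto's support theorem for the radiation fields \cite{sb}.

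Let $h_0$ be the round metric on $\ms=\ms^{n-1}.$ If $u(r)$ is a family of functions or tensors on a compact manifold, $|u|_j$ denotes the sum of the norms of its derivatives of order at most $j$ with respect to $r\p_r$ and the compact variables. We write $u\in S^{-\mu}$ if $|u|_j=O(r^{-\mu})$ for every $j.$ A complete connected Riemannian manifold $(X,g)$ will be called asymptotically Euclidean if, outside a compact set, it is a finite union of ends $(r_*,\infty)\times\ms$ on which
\begin{gather}
g=dr^2+r^2h(r), \qquad h-h_0\in S^{-\eps}, \label{metric}
\end{gather}
for some $\eps\in(0,1).$ As we recall in Section \ref{geod}, every metric on the exterior of a ball in $\mr^n$ with $\p^\alpha(g_{ij}-\delta_{ij})=O(|z|^{-\eps-|\alpha|})$ can be put in this form. In the class of \cite{mel,sb}, $h$ is a smooth function of $1/r.$ That class leaves out the Schwarzschild metric, for which $h-h_0$ is of size $r^{-1}\log r.$

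On an end we identify $u$ with $r^{\frac{n-1}{2}}(\det h/\det h_0)^{\frac14}u,$ and we write $u\sim v$ if
$$\lim_{\rho\rightarrow\infty}\ \rho^{-1}\int_\rho^{2\rho}\|u-v\|^2_{L^2(\ms)}\,dr=0.$$
Let $\Delta_g\geq0$ be the Laplacian and let $R(\la)=(\Delta_g-\la^2)^{-1},$ $\im\la>0.$ The following facts are known. For (a)--(c) see \cite{is1,is2,il}, and for (d) see \cite{cv}.

\begin{thm}\label{known} Let $\la>0.$

{\rm (a)} As a map from $r^{-1}L^2$ to $rL^2,$ the resolvent extends continuously to $\la.$ If $e\in r^{-1}L^2,$ then on each end $R(\la)e\sim e^{i\la r}\beta,$ with $\beta\in L^2(\ms).$

{\rm (b)} Given a function $a\in L^2(\ms)$ for each end, there is a unique solution of $(\Delta_g-\la^2)u=0$ such that on each end $u\sim e^{-i\la r}a+e^{i\la r}a'$ for some $a'\in L^2(\ms).$

{\rm (c)} A solution on $\{r>r_1\}$ in one end with $u\sim 0$ vanishes identically.

{\rm (d)} If $r_1$ is large, $\|r^{-1}1_{r>r_1}R(\la)1_{r>r_1}r^{-1}\|=O(\la^{-1})$ as $\la\rightarrow\infty.$
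\end{thm}

We fix one end, and take $a=0$ on the others. We denote the solution in (b) by $u_a,$ and we call the map $S(\la)a=a'$ on the chosen end the scattering matrix. When there is a single end, it is the stationary form of the operator which takes the backward radiation field of Friedlander \cite{fried} to the forward one.

For asymptotically hyperbolic manifolds the scattering matrix at all energies determines the manifold \cite{sbhyp}. Isozaki and Lassas \cite{il} obtained this conclusion for very general ends by the boundary control method of \cite{bk}, assuming that the metric on one end is known. For short range metrics with a Taylor expansion at infinity, Joshi and S\'a Barreto \cite{jsb} recovered the expansion. For potentials, long range expansions are recovered in \cite{wy}. These results leave the following

\begin{conj} Does $S(\la)$ determine $(X,g)$ if all that is known about the metric is \eqref{metric}?
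\end{conj}

The coordinate $r$ in \eqref{metric} is not unique, and this has to be taken into account. For $\sigma\in C^\infty(\ms)$ let $L\sigma=\nabla^2\sigma+\sigma h_0.$ In the coordinates $z=(r+\sigma(y))y+\nabla\sigma(y)$ the Euclidean metric has the form \eqref{metric} with $h=h_0+2r^{-1}L\sigma+O(r^{-2}).$ Its scattering matrix is multiplied by $e^{i\la(\sigma(y)+\sigma(-y))},$ and so it does not change if $\sigma$ is odd. Thus the first assertion of our main result cannot be improved.

\begin{thm}\label{main} Let $(X_1,g_1)$ and $(X_2,g_2)$ be asymptotically Euclidean manifolds of dimension $n\geq3.$ Suppose that $\|S_1(\la)-S_2(\la)\|\rightarrow0$ as $\la\rightarrow\infty.$ Then on the chosen ends the following hold.

{\rm (i)} There is an odd function $\sigma\in C^\infty(\ms)$ such that $r(h_2-h_1)\rightarrow L\sigma$ as $r\rightarrow\infty.$

{\rm (ii)} If this limit is zero, then $h_1(r)=h_2(r)$ for all large $r.$

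{\rm (iii)} If the limit is zero and $S_1(\la)=S_2(\la)$ on an open interval, then $(X_1,g_1)$ and $(X_2,g_2)$ are isometric.
\end{thm}

The vanishing of the limit can be ensured by a condition on each metric separately. Let $h^{\rm odd}$ be the odd part of $h$ under the antipodal map. We say that the coordinates are normalized if
\begin{gather}
h^{\rm odd}=\sum_{0<\mu\leq1,\ p\geq0} r^{-\mu}(\log r)^p\,h_{\mu,p}+o(r^{-1}), \label{norm}
\end{gather}
where the sum is finite and $h_{1,0}$ is $L^2$ orthogonal to the range of $L.$ Nothing is required of the even part.

\begin{cor}\label{coro} If $n\geq 3,$ an asymptotically Euclidean manifold is determined up to isometry by the scattering matrix of one end, taken in normalized coordinates, for $\la$ in any half-line $(\la_0,\infty).$
\end{cor}

This applies to every asymptotically Schwarzschild end, that is, to
\begin{gather}
g_{ij}=\Big(1+\frac{2m}{|z|}\Big)\delta_{ij}+|z|^{-2}q_{ij}\Big(\frac1{|z|},\frac{z}{|z|}\Big), \qquad q_{ij}\in C^\infty([0,1)\times\ms), \label{schw}
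\end{gather}
with $m\in\mr$ and $q$ unknown. We do not know whether the vanishing of the limit is needed in (iii). Our proof does not cover $n=2,$ or cones over manifolds other than the sphere.

The main step is a nonlinear version of Helgason's support theorem \cite{helg}: if two metrics scatter distant geodesics in the same way and their difference decays rapidly, then they coincide near infinity. We prove a Carleman estimate with the weights $r^N$ for the X-ray transform of $g_1.$ It loses derivatives and a power of $N.$ But the X-ray transform of $g_2-g_1$ is quadratically small, and an iteration in $N$ absorbs both losses.

Several ingredients come from earlier work. The use of a quadratic remainder together with interpolation follows Stefanov and Uhlmann \cite{su}. The use of geodesics nearly tangent to a convex foliation is due to Uhlmann and Vasy \cite{uv}, and for metrics to Stefanov, Uhlmann and Vasy \cite{suv}. The parabolic scaling in Section \ref{carl} is that of Vasy \cite{vasy}, and the restriction to distant planes in Section \ref{dec} is used for potentials in \cite{wy}. The linear X-ray transform on asymptotically conic spaces is studied in \cite{glt,vz,jv}.

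\section{Geodesics Near Infinity}\label{geod}

We use the Cartesian coordinates $z=ry$ as well as $(r,y).$ The dilation $r\mapsto br,$ followed by division of $g$ by $b^2,$ replaces $h(r)$ by $h(br).$ We refer to this as rescaling by $b.$ The rescaled metric satisfies the hypothesis of the next lemma with $\kappa=b^{-\eps}.$

\begin{lemma}\label{exp} Suppose that $|\p^\alpha(g_{ij}-\delta_{ij})|\leq C_\alpha\kappa|z|^{-\eps-|\alpha|}$ for $|z|\geq\frac14.$ If $\kappa$ is small, then for $\ha\leq|z|\leq2$ and $V\cdot z\geq-\ha|V||z|,$
$$|\p_z^\alpha\p_V^\beta(\exp_zV-z-V)|\leq C_{\alpha\beta}\,\kappa\lan V\ran^{1-|\beta|}.$$
\end{lemma}
\begin{proof} For bounded $V$ this is the smooth dependence of solutions of ordinary differential equations on parameters. Let $\ga(t)=\exp_z(tv),$ with $|v|=1$ and $t\geq0.$ As long as $|\dot\ga-v|\leq\frac1{10}$ we have $|\ga|\geq c\lan t\ran,$ and so $|\ddot\ga|\leq C\kappa\lan t\ran^{-1-\eps}.$ Hence $|\dot\ga-v|\leq C\kappa$ for all $t.$ By induction on its order, any derivative $q$ of $\ga$ with respect to $(z,v)$ satisfies
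$$|\ddot q|\leq C\kappa\lan t\ran^{-1-\eps}\big(1+|\dot q|+\lan t\ran^{-1}|q|\big),$$
and the last factor is bounded by Gronwall's inequality. The higher derivatives in $t$ are given by the geodesic equation. So $\ddot\ga$ is a symbol of order $-1-\eps$ in $t,$ with seminorms $O(\kappa),$ and we integrate twice.
\end{proof}

We can now justify the two claims about coordinates made in the introduction. Given a metric with $\p^\alpha(g_{ij}-\delta_{ij})=O(|z|^{-\eps-|\alpha|}),$ cut it off so that it is Euclidean in a large ball. By the proof of Lemma \ref{exp}, $\exp_0$ is a diffeomorphism and $\exp_0(ry)-r\Psi(y)\in S^{1-\eps},$ where $\Psi$ is a diffeomorphism of $\ms$ close to the identity. By the Gauss lemma, \eqref{metric} holds in the coordinates $(r,\Psi(y)).$

For \eqref{schw}, set $x=1/|z|$ and $r=x^{-1}-m\log x+\varphi.$ After division by $x^2,$ the equation $|dr|_g^2=1$ is a smooth first order equation for $\varphi,$ for which $\{x=0\}$ is non-characteristic. We solve it with $\varphi|_{x=0}=m,$ and extend $y$ from $x=0$ along the smooth transversal vector field $x^{-2}\nabla r.$ This gives \eqref{metric} with $h=(1-2mr^{-1}\log r)h_0+o(r^{-1}),$ so these coordinates are normalized.

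We return to \eqref{metric}. Since $\nabla^2r=r(h+\ha r\p_rh),$
\begin{gather}
\nabla^2(r^2)\geq g \quad\text{ for large } r. \label{convex}
\end{gather}
So a geodesic tangent to a large sphere $\{r=b\}$ stays in $\{r\geq b\}$ and goes to infinity in both directions. We call the point of tangency its vertex. Let $\eta$ be the covector dual to $y,$ and let $p=(1-r^{-2}h^{-1}(\eta,\eta))^{\frac12}.$ Along a unit speed geodesic $\dot r=\pm p,$ and away from the vertex
\begin{gather}
\frac{dy}{dr}=\mp\p_\eta p,\qquad \frac{d\eta}{dr}=\pm\p_yp,\qquad \frac{d}{dr}(t\mp r)=\pm\Big(\frac1p-1\Big). \label{tails}
\end{gather}

After rescaling by $b,$ we cover the geodesic by a middle part $r\leq 3,$ which has bounded length, and two tails $r\geq2.$ On the tails the right sides of \eqref{tails}, and all their derivatives in $(y,\eta),$ are $O(r^{-2}).$ The geodesic is thus obtained by solving three systems with uniformly smooth coefficients on intervals of finite measure, the measure being $dt$ or $r^{-2}dr.$ These systems differ from the Euclidean ones by $O(b^{-\eps}).$ Gronwall's inequality has the following consequences.

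\smallskip
(G1) The limits $(y_\pm,\eta_\pm)$ of $(y,\eta)$ as $t\rightarrow\pm\infty$ exist. We normalize $t$ so that $t+r\rightarrow0$ as $t\rightarrow-\infty.$ Then $T=\lim_{t\rightarrow\infty}(t-r)$ exists. Every $(y_-,\eta_-)$ with $|\eta_-|$ large comes from exactly one geodesic, and $b/|\eta_-|\rightarrow1$ as $|\eta_-|\rightarrow\infty.$

(G2) The rescaled geodesic depends smoothly on $\log b$ and on the position and direction at the vertex, with uniform bounds. Here it is described by $(r,\dot r,y,\eta)$ at fixed $t$ on the middle part, and by $(y,\eta,t\mp r)$ at fixed $r\leq\infty$ on the tails.

(G3) Let $h_\tau=h+\tau k,$ with $k\in S^{-\eps}$ and $0\leq\tau\leq1,$ and keep $(y_-,\eta_-)$ fixed. Then the $\tau$ derivatives of the quantities in (G2), and of $\log b,$ are $O(\sup|k|_1).$ The supremum is taken along the geodesic of $h_\tau.$

\begin{prop}\label{beams} Under the hypothesis of Theorem \ref{main}, the maps $(y_-,\eta_-)\mapsto(y_+,\eta_+,T)$ of $g_1$ and $g_2$ coincide for large $|\eta_-|.$
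\end{prop}
\begin{proof} Fix a geodesic $\ga$ of $g=g_1$ or $g_2$ which lies in the region $r>r_1$ of Theorem \ref{known}(d). We use a Gaussian beam $v=\la^{\frac{n-1}4}\chi\, c\, e^{i\la\phi}$ along $\ga,$ see \cite{ral}. Here $\chi$ is a cut-off to a neighborhood of $\ga,$ and $\phi(\ga(t))=t.$ The function $|d\phi|^2_g-1$ vanishes to third order on $\ga,$ the transversal Hessian of $\im\phi$ is positive definite, and $c$ solves the transport equation on $\ga.$

We need to follow the beam to infinity. On the tails we take $c=c(r)$ and, in local coordinates near $y_\pm,$
$$\phi=\pm r+\psi,\qquad \psi=(t(r)\mp r)+\eta(r)\cdot(y-y(r))+\ha H(r)(y-y(r),y-y(r)).$$
The graph of $H$ is transported by the linearization of the first two equations in \eqref{tails}. This is a real linear Hamiltonian system with coefficients $O(r^{-2}),$ so its flow extends to $r=\infty$ and preserves the condition $\im H>0.$ The transport equation has the form $c'=O(r^{-2})c.$ We may therefore prescribe $H=iI$ and $c=1$ at $t=-\infty,$ and then $H$ and $c$ have limits at $t=+\infty,$ with $\im H_+>0$ and $c_+\neq0.$ On the tails $\p_r\psi$ and $\p_r^2\psi$ are $O(r^{-2}),$ together with their $y$ derivatives, and $\chi$ can be taken independent of $r$ for large $r.$ Hence $e=(\Delta_g-\la^2)v$ satisfies
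$$|e|\leq Cr^{-2}\la^{\frac{n-1}4}\big(\la^2|y-y(r)|^3+\la|y-y(r)|+1\big)e^{-\la|y-y(r)|^2/C}$$
there. The corresponding bound on the middle part is the usual one. Thus $\|re\|_{L^2}=O(\la^{\frac12}).$

We have $v\sim e^{-i\la r}a+e^{i\la r}\tilde a,$ where $a$ is bounded in $L^2(\ms)$ and depends only on $(y_-,\eta_-)$ and $\la,$ and
$$\tilde a=\la^{\frac{n-1}4}\chi\, c_+\exp i\la\big(T+\eta_+\cdot(y-y_+)+\ha H_+(y-y_+,y-y_+)\big).$$
Since $u_a=v-R(\la)e,$ we get $S(\la)a=\tilde a-\beta,$ with $\beta$ as in Theorem \ref{known}(a). Green's formula and Theorem \ref{known}(d) give $\la\|\beta\|^2\leq|\lan R(\la)e,e\ran|=O(1).$

So $\|\tilde a_1-\tilde a_2\|\rightarrow0,$ while $\|\tilde a_1\|$ and $\|\tilde a_2\|$ have positive limits. Two such Gaussians with different centers $(y_+,\eta_+)$ are asymptotically orthogonal, so the centers agree. Then $e^{i\la(T_1-T_2)}$ has a limit as $\la\rightarrow\infty,$ and hence $T_1=T_2.$
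\end{proof}

\section{Decay Estimates}\label{dec}

Let $k(r)\in S^0$ be a family of symmetric $2$-tensors on $\ms.$ We define the normalized X-ray transform
\begin{gather*}
J_gk(b,y,\omega)=\frac1b\int_\mr r^2k(\dot y,\dot y)\,dt.
\end{gather*}
The integral is taken over the unit speed geodesic of $g$ with vertex $(b,y),$ whose direction there is that of the $h_0$-unit vector $\omega.$ The integrand equals $r^{-2}k(h^{-1}\eta,h^{-1}\eta),$ and so (G2) gives
\begin{gather}
|J_gk|_j\leq C_j\sup_{r\geq b}|k|_j. \label{apriori}
\end{gather}
We write $J_0$ for the transform of the Euclidean metric. If $c(s),$ $0\leq s\leq\pi,$ is the half great circle swept out by a line, then
\begin{gather}
J_0k=\int_0^\pi k\big(b/\sin s\big)(\dot c(s),\dot c(s))\,ds. \label{flat}
\end{gather}

In the rest of this section we assume the hypothesis of Theorem \ref{main}, and set
$$k=h_2-h_1,\qquad M_1(b)=\sup_{r\geq b}|k|_1.$$

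\begin{lemma}\label{quad} For large $b,$
\begin{gather}
|J_{g_1}k|\leq CM_1(b)^2, \label{quad1}\\
|J_0k|\leq Cb^{-\eps}M_1(b/2). \label{quad2}
\end{gather}
\end{lemma}
\begin{proof} Let $\ga_0$ be a geodesic of $g_1$ with vertex on $\{r=b\}.$ Let $\ga_\tau$ be the geodesic of $dr^2+r^2(h_1+\tau k)$ with the same $(y_-,\eta_-).$ Let $b'\leq b$ be the smallest value of $r$ on these geodesics, $0\leq\tau\leq1.$ By (G3), $\log(b/b')\leq CM_1(b').$ Since $|k|_2=O(r^{-\eps}),$ it follows that $M_1(b')\leq M_1(b)+Cb^{-\eps}M_1(b').$ So $M_1(b')\leq2M_1(b)$ for large $b.$

We rescale by $b,$ apply the first variation formula to the length of $\ga_\tau\cap\{r\leq\rho\},$ and let $\rho\rightarrow\infty.$ This gives
\begin{gather}
\p_\tau T=\eta_+\cdot\p_\tau y_++\ha\int_{\ga_\tau}r^2k(\dot y,\dot y)\,dt. \label{var}
\end{gather}
By Proposition \ref{beams}, $T$ and $y_+$ take the same values at $\tau=0$ and $\tau=1.$ In particular, in local coordinates and by (G3),
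$$\int_0^1\eta_+\cdot\p_\tau y_+\,d\tau=\int_0^1(\eta_+(\tau)-\eta_+(0))\cdot\p_\tau y_+\,d\tau=O(M_1(b)^2).$$
The integrand in \eqref{var} and its first derivatives with respect to the variables in (G2) are $O(r^{-2}M_1(b)).$ So, by (G3) again, the integral differs from its value at $\tau=0$ by $O(M_1(b)^2).$ That value is $J_{g_1}k.$ Integrating \eqref{var} in $\tau$ proves \eqref{quad1}.

The last comparison also applies to the family $h_0+\tau(h_1-h_0).$ It shows that the rescaled integrals of $k$ over a line, and over the geodesic of $g_1$ with the same $(y_-,\eta_-),$ differ by $O(b^{-\eps}M_1(b/2)).$ Together with \eqref{quad1} this proves \eqref{quad2}.
\end{proof}

\begin{prop}\label{rapid} There is an odd function $\sigma\in C^\infty(\ms)$ such that $rk\rightarrow L\sigma.$ If $L\sigma=0,$ then $k\in S^{-\infty}.$
\end{prop}
\begin{proof} Suppose that $k\in S^{-\mu},$ $\mu>0,$ and choose $\nu\neq1$ and $\nu'$ with $\mu+\frac\eps2<\nu<\nu'<\mu+\eps.$ By \eqref{apriori}, \eqref{quad2} and interpolation, $J_0k\in S^{-\nu'}.$

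We regard $f=r^2k$ as a tensor on $\mr^n,$ defined for large $|z|.$ Let $\Pi$ be a $2$-plane through $z$ whose distance from the origin is at least $|z|/2.$ In orthonormal coordinates on $\Pi$ let
$$K=\p_2^2f_{11}-2\p_1\p_2f_{12}+\p_1^2f_{22}.$$
This function does not depend on the choice of coordinates, and it is a symbol of order $-2-\mu.$ Let $I(\theta,p)=bJ_0k$ be the integral of $f$ over the line in $\Pi$ with angle $\theta$ and signed distance $p$ from $z.$ For these lines $b$ is comparable to $|z|+|p|,$ so
$$|\p_p^jI|\leq C_j(|z|+|p|)^{1-\nu'-j}.$$
Taking the first axis along the line, we see that the Radon transform of $K$ is $\p_p^2I.$ Radon's inversion formula gives
$$K(z)=-\frac1{2\pi^2}\int_0^\pi{\rm p.v.}\int_\mr\frac{\p_p^3I(\theta,p)}{p}\,dp\,d\theta=O(|z|^{-2-\nu'}).$$

Let $R'$ be the linearization at the Euclidean metric, in the direction $f,$ of the curvature tensor. Its sectional value on $\Pi$ is $-\ha K(z).$ Since $n\geq3,$ the planes considered contain an open subset of the Grassmannian, and an algebraic curvature tensor is determined by its sectional values on such a set. So $R'=O(r^{-2-\nu'}),$ and by interpolation $R'$ is a symbol of order $-2-\nu.$

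The shape operator of the spheres has linearization $\ha\p_rk.$ Hence, by the Riccati and Codazzi equations, up to sign $R'$ has the components
\begin{gather}
\frac1{2r}\p_r^2(rk_{ij}) \quad\text{ and }\quad \frac1{2r}\p_r(\nabla_ik_{jl}-\nabla_jk_{il}), \label{comp}
\end{gather}
where the indices refer to an orthonormal frame of $h_0$ and $\nabla$ is its connection. Since $\p_r(rk)\rightarrow0,$ the first of these gives $\p_r(rk)\in S^{-\nu}.$ Therefore
\begin{gather}
k\in S^{-\nu} \text{ if }\nu<1,\qquad k-r^{-1}k_1\in S^{-\nu}\text{ if }\nu>1, \label{gain}
\end{gather}
where $k_1=\lim rk.$ Starting from $\mu=\eps,$ we reach the second case after finitely many steps.

At that point the second component in \eqref{comp} shows that $\nabla k_1$ is symmetric. This means that $k_1,$ viewed as a one form on $\ms$ with values in $\mr^n,$ is closed. As $\ms$ is simply connected, $k_1=d\Phi$ with $\Phi:\ms\rightarrow\mr^n.$ The function $\sigma=\Phi\cdot y$ satisfies $L\sigma=k_1.$ By \eqref{flat},
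$$0=\lim_{b\rightarrow\infty}bJ_0k=\int_0^\pi\big((\sigma\circ c)''+\sigma\circ c\big)\sin s\,ds=\sigma(c(0))+\sigma(c(\pi)),$$
so $\sigma$ is odd. If $k_1=0,$ then \eqref{gain} improves $\mu$ by $\frac\eps2$ indefinitely.
\end{proof}

\section{Carleman Estimates}\label{carl}

In this section $g$ is any metric of the form \eqref{metric}, and $n\geq3.$

\begin{thm}\label{carleman} If $R$ is large, there exist $j,$ $N_0$ and $C$ such that for every $N\geq N_0$ and every $k\in S^{-\infty}$ supported in $\{r\geq2R\},$
\begin{gather}
\sup r^N|k|\leq CN^{\frac12}\sup_{b\geq R}b^N|J_gk|_j. \label{carle}
\end{gather}
\end{thm}

We fix an integer $s>\frac n2+1,$ take $j=s+3,$ and write
$$A=\sup r^N|k|,\qquad D=N^{\frac12}\sup_{b\geq R}b^N|J_gk|_j.$$

It is convenient to use coordinates adapted to the weight. Given a center $(r_0,y_0)$ with $r_0\geq2R,$ let $y$ be normal coordinates on $\ms$ at $y_0,$ and let
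\begin{gather}
x=N\log(r/r_0),\qquad w=N^{\frac12}y,\qquad F=Nr_0^{N-2}\,r^2k. \label{scale}
\end{gather}
We use Latin indices for the $w$ variables, and we denote by $B_\rho$ the ball of radius $\rho$ about the origin in $(x,w).$ The constants below do not depend on $k,$ on the center, or on $N,$ provided $N$ is large. The components of $F$ are
\begin{gather}
F_{xx}=F_{xi}=0,\qquad F_{il}=e^{-(1-2/N)x}\,r^Nk(\p_{y_i},\p_{y_l}). \label{F}
\end{gather}

We have $g=N^{-1}r^2(N^{-1}dx^2+h_{il}dw_idw_l).$ Its Christoffel symbols are
\begin{gather}
\begin{gathered}
\Gamma^x_{il}=-(h+\ha r\p_rh)_{il},\qquad \Gamma^x_{xi}=\Gamma^i_{xx}=0,\\
\Gamma^x_{xx}=N^{-1},\qquad\Gamma^i_{xl}=O(N^{-1}),\qquad\Gamma^i_{lm}=O(N^{-\frac12}),
\end{gathered}\label{gamma}
\end{gather}
where the bounds hold in $C^\infty(B_\rho)$ for every fixed $\rho.$ Let $Q$ be the value of $h+\ha r\p_rh$ at the center, which is close to the identity. Up to $O(N^{-\frac12}),$ \eqref{gamma} is the connection whose only nonzero symbols are $\Gamma^x_{il}=-Q_{il}.$ This model connection is flat, since $x-\ha Q(w,w)$ and $w$ are affine coordinates for it. Its exponential map is
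\begin{gather}
\exp_{(x,w)}(V_x,V_w)=\big(x+V_x+\ha Q(V_w,V_w),\,w+V_w\big). \label{model}
\end{gather}
In particular, the curvature of the connection \eqref{gamma} is $O(N^{-\frac12})$ in $C^\infty(B_\rho).$

For $Z=(x,w)$ and $v=(\alpha,\omega)\in\mr\times\ms^{n-2},$ let $\ga_{Z,v}(t)=\exp_Z(tv)$ be the geodesic of $g.$ Suppose that $Z$ and $\alpha$ stay in bounded sets. Then $|v|_g^2$ is comparable to $r_0^2/N,$ and \eqref{convex} gives $r^2/r_0^2\geq1+(ct^2-C)/N$ along $\ga_{Z,v}.$ Thus for every $m,$ if $N$ is large enough,
\begin{gather}
(r_0/r)^N\leq C_m\lan t\ran^{-m}\quad\text{ and }\quad |F(\dot\ga_{Z,v},\dot\ga_{Z,v})|\leq C_mA\lan t\ran^{-m},\qquad t\in\mr. \label{weight}
\end{gather}

Let $IF(Z,v)=\int_\mr F(\dot\ga_{Z,v},\dot\ga_{Z,v})\,dt.$ By \eqref{model}, the vertex of $\ga_{Z,v}$ and the direction there are uniformly smooth functions of $(Z,v)$ in the coordinates \eqref{scale}. Since $IF=Nr_0^{N-2}|v|_g\,b\,J_gk,$ we obtain
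\begin{gather}
\|IF\|_{C^j}\leq CD \quad\text{ on bounded sets of } (Z,v). \label{data}
\end{gather}
We choose an even function $\chi\in C_0^\infty(\mr),$ with $\chi\geq0$ and $\chi(0)>0,$ and define
$$\mcn F(Z)=\int_{\ms^{n-2}}\int_\mr\chi(\alpha)\,IF(Z,v)\;v\otimes v\;d\alpha\,d\omega.$$
We also fix $\psi\in C_0^\infty(B_4)$ with $\psi=1$ on $B_3.$

\begin{lemma}\label{far} For large $N,$ $\|\mcn((1-\psi)F)\|_{C^j(B_2)}\leq CA.$
\end{lemma}
\begin{proof} On the support of the integrand $|t|$ is bounded from below. We split the integral smoothly into dyadic pieces on which $|t|$ is comparable to $\ell.$ In each piece we take $Z'=\exp_Z(tv)$ as the variable of integration, so that derivatives in $Z$ do not fall on $F.$ We claim that the $C^j$ norm of the piece is at most
\begin{gather}
C\ell^{C}A\sup(r_0/r)^N, \label{piece}
\end{gather}
where the supremum is taken over the piece and $C$ is independent of $N$ and $\ell.$

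Let $N_1$ be a large constant, and suppose first that $N/\ell^2\geq N_1.$ We pass to the coordinates $(x/\ell^2,w/\ell).$ These are the coordinates \eqref{scale} with $N$ replaced by $N/\ell^2.$ In them $Z$ and $tv$ are bounded, and the exponential map is $C^\infty$ close to \eqref{model}. So $Z'\mapsto tv$ is well defined, and it is uniformly smooth in $(Z,Z').$ Returning to the original variables costs a fixed power of $\ell,$ and \eqref{piece} follows.

If $N/\ell^2\leq N_1,$ we rescale by $r_0$ and use Cartesian coordinates. The vector $V=tv$ makes an angle $O(N^{-\frac12})$ with the sphere, and its length is comparable to $\ell N^{-\frac12}.$ By Lemma \ref{exp}, after a finite partition of unity in $\omega,$ the map $V\mapsto Z'$ is invertible, and the derivatives of its inverse grow at most linearly in $|V|.$ The changes of coordinates cost a fixed power of $N.$ Since $N\leq N_1\ell^2,$ we get \eqref{piece} again.

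By \eqref{weight}, with $m>C,$ the bounds \eqref{piece} can be summed.
\end{proof}

Let
$$A_s=\sup\big(\|F\|_{H^s(B_1)}+\|\p_xF\|_{H^s(B_1)}\big),$$
where the supremum is taken over all centers. It is finite because $k\in S^{-\infty}.$ The changes of coordinates between nearby centers are uniformly smooth, so $\|F\|_{H^s(B_\rho)}\leq C_\rho A_s.$

\begin{lemma}\label{reg} For large $N,$ $A_s\leq C(A+D).$
\end{lemma}
\begin{proof} We first show that $F$ is regular modulo potential tensors. The variables $(t,\alpha,\omega)$ are polar coordinates for $V=tv$ on a cone about $\{V_x=0\}.$ Hence, acting on tensors supported in $B_5,$ $\mcn$ is a classical pseudodifferential operator of order $-1$ with uniformly bounded seminorms, as in \cite{su,uv}. Its principal symbol at $\zeta$ is the quadratic form
$$G\longmapsto2\pi\int\chi(\alpha)\,\delta(\zeta\cdot v)\,|G(v,v)|^2\,d\alpha\,d\omega.$$
As $n\geq3,$ the hyperplane $\zeta^\perp$ contains a nonzero vector with $V_x=0.$ So if the form vanishes at $G,$ then $G(V,V)=0$ on a nonempty open subset of $\zeta^\perp,$ and thus on all of $\zeta^\perp.$ This means that $G=\zeta\otimes\xi+\xi\otimes\zeta$ for some $\xi.$ If also $G\zeta=0,$ then $G=0.$ So $\mcn$ and the Euclidean divergence $\dive$ in $(x,w)$ form a uniformly elliptic overdetermined system.

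Let $d$ be the symmetrized covariant derivative of $g$ on one forms. Let $E$ be a parametrix of the elliptic operator $\dive d$ whose kernel is supported close to the diagonal. We set
$$\theta=E\dive(\psi F),\qquad G=\psi F-d\theta.$$
Both are supported in $B_5,$ and
$$\|\theta\|_{H^{s+1}}\leq CA_s,\qquad \|G\|_{L^2}+\|\dive G\|_{H^{s+1}}\leq CA.$$
Since $d\theta(\dot\ga,\dot\ga)$ is the derivative of $\theta(\dot\ga),$ we have $\mcn d\theta=0.$ Therefore $\mcn G=\mcn F-\mcn((1-\psi)F).$ By \eqref{data} and Lemma \ref{far}, its $H^{s+3}(B_2)$ norm is at most $C(A+D).$ Elliptic regularity gives
\begin{gather}
\|G\|_{H^{s+2}(B_1)}\leq C(A+D). \label{G}
\end{gather}

To eliminate $\theta$ we use some components of the Saint-Venant operator,
$$(WF)_{il}=\nabla_x\nabla_xF_{il}-\nabla_x\nabla_iF_{xl}-\nabla_x\nabla_lF_{xi}+\nabla_i\nabla_lF_{xx}.$$
In $Wd\theta$ the third covariant derivatives of $\theta$ cancel after they are commuted. What remains is a sum of products of the curvature with $\nabla\theta,$ and of its covariant derivative with $\theta.$ So $\|Wd\theta\|_{H^s}\leq CN^{-\frac12}A_s.$

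On the other hand, \eqref{F} and \eqref{gamma} give $\nabla_iF_{xl}=-\Gamma^m_{ix}F_{ml}$ and $\nabla_xF_{xx}=\nabla_lF_{xx}=0.$ It follows that $WF-\p_x^2F$ is a linear combination of the components of $F$ and $\p_xF,$ with coefficients which are $O(N^{-1})$ in $C^\infty.$ Since $F=G+d\theta$ on $B_3,$ we deduce from \eqref{G} that for every center
\begin{gather}
\|\p_x^2F\|_{H^s(B_1)}\leq C(A+D)+CN^{-\frac12}A_s. \label{dxx}
\end{gather}

Moving the center to $(r_0e^{\tau/N},y_0),$ $\tau\geq0,$ translates $x$ by $\tau$ and multiplies $F$ by $e^{(1-2/N)\tau}.$ So the $H^s(B_1)$ norm of $\p_x^2F(x+\tau,w)$ is at most $e^{-\tau/2}$ times the right side of \eqref{dxx}. Now
$$F=\int_0^\infty\tau\,\p_x^2F(x+\tau,w)\,d\tau,\qquad \p_xF=-\int_0^\infty\p_x^2F(x+\tau,w)\,d\tau.$$
Hence $A_s\leq C(A+D)+CN^{-\frac12}A_s,$ and the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{carleman}] Suppose there are no such $N_0$ and $C.$ Then there is a sequence of tensors, with $N\rightarrow\infty,$ for which $A=1$ and $D\rightarrow0.$ For each of them we take as center a point where $r^N|k|=1.$ By Lemma \ref{reg} and the Sobolev embedding theorem, along a subsequence $F$ converges locally uniformly on $\mr^n$ to a tensor $F_\infty,$ and $Q$ converges to some $Q_\infty>0.$ By \eqref{F}, $F_\infty$ has only $w$ components, $|F_\infty(0)|=1,$ and $|F_\infty|\leq e^{-x}.$

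Fix $\omega\in\ms^{n-2}.$ Let $q=Q_\infty(\omega,\omega)$ and $u=e^xF_\infty(\omega,\omega),$ which is a bounded function. By \eqref{model}, \eqref{weight} and dominated convergence, we can pass to the limit in \eqref{data} with $v=(0,\omega).$ We find that
$$\int_\mr e^{-qt^2/2}\,u(x+\ha qt^2,\,w+t\omega)\,dt=0\quad\text{ for all }(x,w).$$
Thus the Fourier transform $\widehat u(\xi,\zeta)$ is annihilated by the smooth function
$$\int_\mr e^{-q(1-i\xi)t^2/2+it\zeta\cdot\omega}\,dt=\Big(\frac{2\pi}{q(1-i\xi)}\Big)^{\frac12}\exp\Big(-\frac{(\zeta\cdot\omega)^2}{2q(1-i\xi)}\Big).$$
This function has no zeros, so $u=0.$ Since $\omega$ is arbitrary, $F_\infty=0,$ which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

Part (i) is contained in Proposition \ref{rapid}. Suppose that $L\sigma=0,$ so that $k=h_2-h_1\in S^{-\infty}.$ Let $M_0(b)=\sup_{r\geq b}|k|.$

All derivatives of $k$ are bounded, and by \eqref{apriori} so are those of $J_{g_1}k.$ We apply the interpolation inequalities for derivatives on the half-cylinders $\{\log r\geq\log b\},$ whose constants do not depend on $b.$ For every $\vartheta<1,$ they give $M_1(b)\leq CM_0(b)^\vartheta$ and, in view of \eqref{quad1}, $|J_{g_1}k|_j\leq CM_1(b)^{2\vartheta}.$ We take $2\vartheta^2=\frac32$ and obtain, for $R$ large,
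\begin{gather}
|J_{g_1}k|_j\leq CM_0(b)^{\frac32},\qquad b\geq R. \label{super}
\end{gather}

Let $\chi_R(r)$ be a smooth function equal to $0$ for $r\leq2R$ and to $1$ for $r\geq3R.$ Then $J_{g_1}(\chi_Rk)=J_{g_1}k$ for $b\geq3R,$ and $|J_{g_1}(\chi_Rk)|_j$ is bounded for $R\leq b\leq3R.$ Let
$$\rho(N)=\max\Big\{3R,\ \Big(\sup_{r\geq3R}r^N|k|\Big)^{1/N}\Big\},$$
which is finite for every $N.$ For $b\geq3R,$
$$b^NM_0(b)^{\frac32}=\big(b^{2N/3}M_0(b)\big)^{\frac32}\leq\rho(2N/3)^N.$$
So Theorem \ref{carleman}, applied to $\chi_Rk,$ and \eqref{super} give
$$\rho(N)\leq\big(CN^{\frac12}\big)^{1/N}\rho(2N/3),\qquad N\geq N_0.$$
Along the sequence $N_l=(\frac32)^lN_0$ the product of the factors $(CN_l^{1/2})^{1/N_l}$ converges. Hence there is $\rho_*<\infty$ such that $\rho(N_l)\leq\rho_*$ for all $l.$ This says that $|k|\leq(\rho_*/r)^{N_l}$ for $r\geq 3R.$ Letting $l\rightarrow\infty$ we find that $k=0$ for $r>\rho_*,$ which proves (ii).

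The proof of (iii) is now the usual argument for a known end, compare \cite{il}. The metrics coincide on $\Omega=\{r>\rho_*\}.$ Let $\la$ be such that $S_1(\la)=S_2(\la).$ By Theorem \ref{known}(c), for every $a$ the solutions $u_a$ on $X_1$ and $X_2$ agree on $\Omega.$ Let $e\in C_0^\infty(\Omega),$ and write $R_i(\la)e\sim e^{i\la r}\beta_i$ on the chosen end. Green's formula gives
$$\int_\Omega e\,u_a=-2i\la\int_\ms\beta_i\,a,\qquad i=1,2,$$
and so $\beta_1=\beta_2.$ By Theorem \ref{known}(c) again, $R_1(\la)e=R_2(\la)e$ on $\Omega.$

Both sides are holomorphic in $\im\la>0,$ and they are continuous up to an interval on which they agree. So they agree for all $\la$ in the upper half-plane. By Stone's formula, all bounded continuous functions of $\Delta_{g_1}$ and $\Delta_{g_2}$ have the same Schwartz kernel on $\Omega\times\Omega.$ In particular, for the two wave equations, a source supported in $(0,\infty)\times\Omega$ produces the same wave in $(0,\infty)\times\Omega.$ By \cite[Theorem 2]{hlos}, this source-to-solution map on a nonempty open set determines a smooth, complete, connected Riemannian manifold up to isometry. This proves Theorem \ref{main}. \qed

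\smallskip
To prove Corollary \ref{coro}, suppose that $S_1=S_2$ on $(\la_0,\infty)$ and that both metrics satisfy \eqref{norm}. By (i), $r(h_2^{\rm odd}-h_1^{\rm odd})\rightarrow L\sigma.$ So all the coefficients in the two expansions agree, except possibly those of $r^{-1},$ whose difference is $L\sigma.$ This difference is orthogonal to the range of $L,$ and therefore it is zero. The corollary follows from (iii).

\end{document}
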